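\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,times}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\Swap}{\mathrm{Swap}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\oD}{\mathsf D}
\newcommand{\oK}{\mathsf K}
\newcommand{\oL}{\mathsf L}
\newcommand{\oP}{\mathsf P}
\newcommand{\oT}{\mathsf T}

\title{Inertial Regret Matching in General-Sum Games:\\ Near-$1/T$ Convergence without Expected Losses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Self-play in general-sum games with $n$ players and $d$ actions is now known to admit constant regret \citep{liu,abbadi,morm,haluo}. These guarantees give each player its exact expected loss vector, which is an average over $d^{n-1}$ action profiles. When a player sees only its losses against the actions that the others actually chose, the best published bound we know of still grows as $\sqrt T$. We show that fast convergence does not require expected losses, even with many players. Our algorithm, \emph{Inertial Softmax Regret Matching} (ISRM), plays pure actions and uses only this realized feedback. For every fixed $\alpha>0$, it has swap regret $\mathrm{poly}(n,d)\,T^\alpha$ in every game, with no communication and no shared randomness. If the players share a random revision schedule, their total swap regret is $O(n^2d^2\log^4T)$. A single deterministic schedule gives $\mathrm{poly}(n,d,\log T)$ swap regret in all games with polynomial-size descriptions. Analogous bounds hold for external regret in extensive-form games. The analysis rests on an explicit density that does not depend on the game, is nearly invariant under play, and is exponentially small wherever regret is large.
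\end{abstract}

\section{Introduction}
No-regret learning explains how players who know little about a game can reach an equilibrium by playing it. In the classical model \citep{hmc}, each player chooses an action and then learns what each of its actions would have cost against the choices of the others. We call this \emph{realized feedback}. Standard algorithms have swap regret of order $\sqrt T$ after $T$ rounds, so empirical play approaches the set of correlated equilibria (CE) at rate $T^{-1/2}$ \citep{bm}.

Over the last decade, optimistic algorithms have improved this rate under self-play to $1/T$. Most recently, \citet{morm} and \citet{haluo} obtained $O(\sqrt n\log d)$ external regret for $n$ players with $d$ actions. This progress, reviewed in Section~\ref{sec:related}, uses a stronger model. Players choose mixed strategies and receive the exact expectation of their loss vector over the others' strategies. That expectation is never observed in actual play, and in a general game it is a sum of $d^{n-1}$ terms. It also cannot simply be replaced by a sample. Optimism needs consecutive loss vectors to be close, whereas independent samples differ by a constant even when the strategies do not move. This leads to the following question:
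\begin{center}
\itshape Can many players converge at a rate close to $1/T$ using only realized feedback?
\end{center}

\paragraph{Contributions.}
We show that they can, using a variant of regret matching that we call \emph{Inertial Softmax Regret Matching} (ISRM). All of our bounds are polynomial in the number of players.
\begin{itemize}
\item For every fixed $\alpha>0$, ISRM has swap regret $\mathrm{poly}(n,d)\,T^\alpha$ in every game (Theorem~\ref{thm:private}). Players use only private coins and never observe one another's actions.
\item With a shared random revision schedule, the bound becomes $O(n^2d^2\log^4T)$. For games with polynomial-size descriptions, the schedule can be fixed in advance, which gives polylogarithmic regret with private coins (Theorem~\ref{thm:public}).
\item The same guarantees hold for external regret in $0/1$-polyhedral games, including extensive-form games, with linear dependence on the dimension (Theorem~\ref{thm:poly}).
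\end{itemize}

The proof follows the \emph{distribution} of the players' regrets. If players could revise their actions at independent Poisson times, ISRM would preserve an explicit product density in every game. A volume estimate would then give logarithmic regret. Most of our work goes into reproducing Poisson revisions accurately in discrete rounds. To do so with private coins, we construct polynomial-size dice with disjoint faces, any few of which imitate independent uniform times.

\section{Related work}\label{sec:related}
\paragraph{Fast rates with expected losses.}
For external regret, \citet{syrgkanis} obtained a $T^{1/4}$ bound and \citet{dfg} a polylogarithmic one. \citet{liu} and \citet{abbadi} removed the dependence on $T$. \citet{morm} reduced the bound to $O(\sqrt n\log d)$, and \citet{haluo} matched it with an adaptive form of Optimistic Hedge that can be kernelized. For swap regret, a parallel line runs through \citet{chenpeng}, \citet{ana1,ana2} and \citet{tsuchiya} to the horizon-independent bound of \citet{mai}. Table~\ref{tab} places our results among these.

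\begin{table}[t]
\centering\small
\caption{Self-play regret in general-sum games. Our bounds hold with high probability for the sum over all players. Here $p\ge1$ is any fixed integer, and $s$ is the number of bits describing the game.}\label{tab}
\medskip
\begin{tabular}{@{}llll@{}}
\toprule
Reference & Feedback & Regret & Bound\\
\midrule
\citet{morm,haluo} & expected & external & $O(\sqrt n\log d)$\\
\citet{ana2} & expected & swap & $O(nd^{5/2}\log T)$\\
\citet{mai} & expected & swap & independent of $T$\\
\citet{bm} & realized & swap & $\tilde O(\sqrt{dT})$\\
\textbf{This work}, private coins & realized & swap & $n^{O(p^3)}d^2\,T^{1/(p+1)}\log T$\\
\textbf{This work}, private coins & realized & swap & $O(n(nd^2+s)\log^4T)$\\
\textbf{This work}, shared random schedule & realized & swap & $O(n^2d^2\log^4T)$\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Realized feedback.}
\citet{foster} proved fast rates under realized feedback for a multiplicative relaxation of regret. That relaxation suffices for welfare guarantees, but it does not improve the rate of convergence to equilibrium. \citet{hn} showed that deterministic algorithms need $2^{\Omega(n)}$ pure-profile queries to find even a $1/2$-approximate CE. One round of realized feedback costs $O(nd)$ such queries, so randomization is necessary for our results.

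\paragraph{Invariant measures.}
Continuous-time regularized learning preserves volume \citep{mpp}. Explicit invariant densities for processes that alternate linear motion with jumps underlie the zig-zag sampler \citep{zigzag}. They also occur for self-repelling diffusions \citep{benaim}, and self-avoidance is known to suppress the $\sqrt T$ fluctuations of occupation counts \citep{ding}. In online discrepancy, \citet{lss} control a random walk by making a fixed law invariant under every input. We borrow this general strategy. Here the density must be preserved by separate players, each of whom sees only its own coordinates.

\paragraph{Fair dice.}
Dice with disjoint faces are permutation-fair if all orderings of their outcomes are equally likely \citep{ford}. With $m$ unweighted dice this requires $2^{\Omega(m)}$ faces, and $2^{O(m\log m)}$ suffice \citep{ghr}. We need fairness only among any $p$ dice and we allow weights, but we must also match moments of the outcomes. Our construction uses the classical device of cancelling errors by group commutators, familiar from nonlinear control and the Solovay--Kitaev theorem.

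\section{Problem setup, algorithm, and main results}

\subsection{Setup and notation}
There are $n\ge2$ players with $d\ge2$ actions each; a player with fewer actions may duplicate one. Player $i$ has an arbitrary loss function $\ell_i:[d]^n\to[0,1]$. In round $t$, the players simultaneously choose a profile $a^t\in[d]^n$, and player $i$ observes only
\[
\ell_i^t=\ell_i(\cdot,a_{-i}^t)\in[0,1]^d.
\]
A player knows its own index, the round number, and $n,d,T$. Its swap regret is
\[
\Swap_i^t=\sum_{b\in[d]}\max_{c\in[d]}\sum_{s\le t:\ a_i^s=b}\bigl(\ell_i^s(b)-\ell_i^s(c)\bigr).
\]
This quantity is nonnegative, bounds the external regret $\Reg_i^t$, and changes by at most $1$ per round. The empirical distribution of $a^1,\dots,a^T$ is a $(\max_i\Swap_i^T/T)$-approximate CE. Throughout, $T\ge2$ and $\delta\in(0,1)$, and $C$ denotes an absolute constant that may change between occurrences.

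\subsection{Inertial Softmax Regret Matching}\label{sec:alg}
Each player stores a randomly shifted and scaled copy of its pairwise regrets. It repeats its action until a \emph{timing rule} tells it to revise.

\begin{center}
\fbox{\begin{minipage}{0.93\linewidth}
\textbf{Algorithm 1: ISRM for player $i$, with step size $\eta\in(0,1]$.}

Draw $z_i(b,c)$ independently and uniformly from $[0,1]$ for $b\ne c$. Set $z_i(b,b)=0$ and $a_i=1$. In each round $t$:
\begin{enumerate}
\item Play $a_i$ and observe $\ell_i^t$.
\item For every $c$, add $\eta\bigl(\ell_i^t(a_i)-\ell_i^t(c)\bigr)$ to $z_i(a_i,c)$.
\item If the timing rule calls for a revision, draw $c$ with probability
\[
Q_i(a_i,c)=\frac{\exp z_i(a_i,c)}{\sum_{c'}\exp z_i(a_i,c')},
\]
and set $a_i\gets c$ with probability $1-\ell_i^t(c)$.
\end{enumerate}
\end{minipage}}
\end{center}

Steps 2 and 3 take $O(d)$ operations. We use two timing rules. Neither depends on the game, and under both, at most one player revises after any round.

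\paragraph{The private rule.}
Fix an integer $p\ge1$. Lemma~\ref{lem:dice} deterministically constructs $np$ weighted dice ``of order $p$''. Their faces are disjoint subsets of $[B]$, where $B\le(np)^{22p^3}$. Give $p$ dice to each player, divide time into blocks of $B$ rounds, and set
\begin{equation}\label{eq:eta-private}
\eta=\frac{T^{-1/(p+1)}}{6nB}.
\end{equation}
At the start of each block, player $i$ privately draws $k_i\sim\mathrm{Poisson}(\eta B)$ and rolls its first $\min\{k_i,p\}$ dice. It revises after those rounds of the block that its dice show.

\paragraph{The scheduled rule.}
Set
\begin{equation}\label{eq:eta-public}
p=\lceil\log_2T\rceil,\qquad M=8p(p+1),\qquad H=8(p+1)M,\qquad \eta=\frac{p}{70H(n+p)}.
\end{equation}
A \emph{schedule} is a sequence $(i_j,\tau_j)_{j\ge1}$ in $[n]\times[H]$. After round~$1$, play proceeds in steps $j=1,2,\dots$. In step $j$, player $i_j$ revises with probability $nM\eta\le1$, and the resulting profile is then played for $\tau_j$ rounds. In the \emph{random schedule}, all entries are independent, $i_j$ is uniform, and $\tau_j$ has the law given by Lemma~\ref{lem:holding}. That law has the same first $p$ moments as the exponential law with mean $M$.

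\paragraph{Comparison with regret matching.}
The procedure of \citet{hmc} also has inertia and also leaves an action according to the regrets accumulated while playing it. The matrix $Q_i$ has one Hedge distribution per row, as in \citet{bm}. What matters in ISRM is the acceptance probability $1-\ell_i^t(c)$, together with a revision rate equal to the step size $\eta$. These choices make the effect of revisions cancel the effect of accumulating regret (Lemma~\ref{lem:balance}).

\subsection{Main results}
\begin{theorem}[Private coins, all games]\label{thm:private}
Suppose that all players use ISRM with the private rule of order $p\ge1$. In every game, with probability at least $1-\delta$,
\[
\max_{t\le T}\sum_{i=1}^n\Swap_i^t\le(np)^{Cp^3}\,d^2\,T^{1/(p+1)}\log\frac T\delta.
\]
\end{theorem}

For each fixed $p$, empirical play is therefore an $\varepsilon$-CE after $\mathrm{poly}(n,d)\cdot\tilde O(\varepsilon^{-1-1/p})$ rounds. If $n,d\le T^{o(1)}$, letting $p$ grow slowly gives regret $T^{o(1)}$. The theorem is asymptotic, since the degree of the polynomial in $n$ grows quickly with $p$. The next theorem has a fixed, small degree.

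\begin{theorem}[Polylogarithmic regret]\label{thm:public}
Suppose that all players use ISRM with the scheduled rule, and let
\[
U(\delta)=C\,(n+\log T)\log^2T\,\Bigl(nd^2\log T+\log\frac1\delta\Bigr).
\]
\begin{enumerate}
\item[(a)] Under the random schedule, every game satisfies $\max_{t\le T}\sum_i\Swap_i^t\le U(\delta)$ with probability at least $1-\delta$.
\item[(b)] For every finite family $\mathcal G$ of games, there is one deterministic schedule under which each game in $\mathcal G$ satisfies $\max_{t\le T}\sum_i\Swap_i^t\le U(\delta/|\mathcal G|)$ with probability at least $1-\delta$ over the private coins.
\end{enumerate}
\end{theorem}

For example, $\mathcal G$ may consist of all games whose losses are computed by Boolean circuits of a given polynomial size. Then $\log|\mathcal G|$ is polynomial, and the regret is $\mathrm{poly}(n,d,\log T)$. In such games, even one exact expected loss is \#P-hard to compute.

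In a \emph{$0/1$-polyhedral game of dimension $\kappa$}, player $i$ chooses $x_i\in\mathcal X_i\subseteq\{0,1\}^\kappa$, observes a vector $g_i(x_{-i})\in[-1,1]^\kappa$, and has loss $\ip{x_i}{g_i(x_{-i})}\in[0,1]$. Extensive-form games with perfect recall take this form in the sequence representation, with chance moves averaged out.

\begin{theorem}[Polyhedral games]\label{thm:poly}
For the variant of ISRM in Appendix~\ref{app:poly}, Theorems~\ref{thm:private} and~\ref{thm:public} hold in $0/1$-polyhedral games, with $\max\{\Reg_i^t,0\}$ in place of $\Swap_i^t$ and $\kappa$ in place of $d^2$.
\end{theorem}

Taking $\kappa=d$ gives external regret linear in $d$ for normal-form games. Some polynomial dependence on $d$ is unavoidable when pure actions are played (Appendix~\ref{app:lower}).

Two standard modifications apply. Restarting on doubling horizons removes the need to know $T$, at a logarithmic cost. A player whose swap regret exceeds the stated bound can switch to the algorithm of \citet{bm}. Against arbitrary opponents, it then incurs only $\tilde O(\sqrt{dT})$ further swap regret.

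\section{Analysis}
We first prove the two swap regret theorems from four lemmas. Sections~\ref{sec:private} and~\ref{sec:public} then analyze the two timing rules. The constructions of the dice and the holding times are in the appendix.

The \emph{state} is $(z,a)\in\R^{nd(d-1)}\times[d]^n$, where $z$ lists the off-diagonal entries of all the $z_i$. Playing the profile $a$ adds $\eta v(a)$ to $z$, where
\[
v(a)_i(b,c)=\one\{a_i=b\}\bigl(\ell_i(b,a_{-i})-\ell_i(c,a_{-i})\bigr).
\]
We write $z^t$ for the value of $z$ after round $t$. With $\ell=\ell_i(\cdot,a_{-i})$, a revision moves player $i$ from $b$ to $c$ with probability
\begin{equation}\label{eq:kernel}
K_i(b,c)=Q_i(b,c)\bigl(1-\ell(c)\bigr)+\one\{b=c\}\sum_{c'}Q_i(b,c')\ell(c').
\end{equation}
Densities are taken with respect to Lebesgue measure times counting measure. Operators act on the right, so that products are read in chronological order:
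\begin{gather*}
(f\oT_s)(z,a)=f(z-sv(a),a),\qquad (f\oD)(z,a)=-\ip{v(a)}{\nabla_zf(z,a)},\\
(f\oK_i)(z,a)=\sum_bf\bigl(z,(b,a_{-i})\bigr)K_i(b,a_i).
\end{gather*}
If the state has density $f$, then it has density $f\oT_\eta$ after a round of play and $f\oK_i$ after a revision by player $i$. Both operations are linear and preserve nonnegativity.

\subsection{From swap regret to an invariant density}
A \emph{tree rooted at $b$} assigns to each action other than $b$ one outgoing edge, so that every directed path ends at $b$. Define
\begin{equation}\label{eq:pi}
h_i(b)=\sum_{\text{trees rooted at }b}\ \prod_{\text{edges }c\to c'}Q_i(c,c'),\qquad
\pi_i(z_i,b)=h_i(b)\prod_{c\in[d]}Q_i(c,c),
\end{equation}
and let $\pi(z,a)=\prod_i\pi_i(z_i,a_i)$. This function is positive and smooth, and it does not depend on the game. We do not normalize it.

The Markov chain tree theorem \citep{tree} states that $\sum_bh_i(b)Q_i(b,c)=h_i(c)$ for every $c$. \citet{ana1} used this theorem to study swap regret. We use the additional fact that $h_i(b)$ does not involve row $b$ of $Q_i$, which is the only row that changes while $b$ is played.

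\begin{lemma}[Balance]\label{lem:balance}
In every game, $\pi\oK_i\le2\pi$ for each $i$, and
\[
\pi\oL=0,\qquad\text{where }\ \oL=\oD+\sum_{i=1}^n(\oK_i-I).
\]
\end{lemma}
\begin{proof}
Fix $(z,a)$ and $i$. Let $\ell=\ell_i(\cdot,a_{-i})$ and $u_i=\sum_cQ_i(a_i,c)\ell(c)-\ell(a_i)\in[-1,1]$. The tree theorem and \eqref{eq:kernel} give
\[
\sum_bh_i(b)K_i(b,a_i)=h_i(a_i)\bigl(1-\ell(a_i)\bigr)+h_i(a_i)\sum_cQ_i(a_i,c)\ell(c)=h_i(a_i)(1+u_i).
\]
No other factor of $\pi$ depends on the action of player $i$. Hence $\pi\oK_i=(1+u_i)\pi$.

Moving $z$ in the direction $v(a)$ changes only row $a_i$ of $z_i$. The only factor of $\pi_i(z_i,a_i)$ that involves this row is $Q_i(a_i,a_i)=1/\sum_c\exp z_i(a_i,c)$. Its logarithmic derivative in this direction is $-\sum_cQ_i(a_i,c)(\ell(a_i)-\ell(c))=u_i$. Therefore $\pi\oD=-\pi\sum_iu_i$.
\end{proof}

The operator $\oL$ describes play in continuous time with independent Poisson revisions. The next lemma shows that approximate invariance in discrete time is enough to bound regret.

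\begin{lemma}[Near-invariance controls regret]\label{lem:volume}
Let $t_0\in\{0,1\}$ be fixed, and let $t_0<t_1<\cdots$ be possibly random integers with gaps at most $G$. Suppose that states $\omega_j$ with $z$-component $z^{t_j}$ form a Markov chain, and that $\omega_0=(z^{t_0},a^1)$. If its transition operator on densities satisfies $\pi\oP\le(1+8/T)\pi$, then with probability at least $1-\delta$,
\[
\max_{t\le T}\sum_i\Swap_i^t\le\frac{Cnd^2\log T+\log(1/\delta)}{\eta}+nG.
\]
\end{lemma}
\begin{proof}
Let $\Phi(z)=\sum_i\sum_b\max_cz_i(b,c)$. Since $z^0\ge0$, we have $\Phi(z^t)\ge\eta\sum_i\Swap_i^t$. Also $Q_i(b,b)\le\exp(-\max_cz_i(b,c))$ and $h_i(b)\le\prod_{c\ne b}\sum_{c'}Q_i(c,c')=1$. Thus
\begin{equation}\label{eq:tail}
\pi(z,a)\le e^{-\Phi(z)}.
\end{equation}

The density of $\omega_0$ is at most $1$ and vanishes unless $\|z\|_\infty\le2$. On that set, every entry of $Q_i$ is at least $e^{-4}/d$. Keeping a single tree in \eqref{eq:pi} gives $\pi\ge1/\Gamma$ there, where $\Gamma=(e^4d)^{2nd}$. So $\omega_0$ has density at most $\Gamma\pi$. By induction, $\omega_j$ has density at most $e^8\Gamma\pi$ for every $j\le T$.

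If $t_j\le T$, then $j\le T$ and $\|z^{t_j}\|_\infty\le T+1$. Integrating \eqref{eq:tail} over this box and summing over profiles and over $j$ gives
\[
\Pr\bigl[\exists j:\ t_j\le T,\ \Phi(z^{t_j})>x\bigr]\le(T+1)\,e^8\,\Gamma\,d^n(2T+2)^{nd^2}e^{-x}.
\]
This is at most $\delta$ for $x=Cnd^2\log T+\log(1/\delta)$. Finally, every round $t\le T$ comes at most $G$ rounds after some $t_j\le t$, and the total swap regret changes by at most $n$ per round.
\end{proof}

Both timing rules meet the hypothesis of this lemma.

\begin{lemma}[Near-invariance under the private rule]\label{lem:private}
For $0<\eta\le1/(6nB)$, the transition operator of one block satisfies $\pi\oP\le\bigl(1+8(6nB\eta)^{p+1}\bigr)\pi$.
\end{lemma}

\begin{lemma}[Near-invariance under the random schedule]\label{lem:public}
With the parameters in \eqref{eq:eta-public}, the transition operator of one step satisfies $\pi\oP\le(1+2^{-p})\pi$.
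\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:private}]
Let $t_j=jB$, and let $\omega_j$ be the state after $j$ complete blocks. By \eqref{eq:eta-private} and Lemma~\ref{lem:private}, we have $\pi\oP\le(1+8/T)\pi$. Lemma~\ref{lem:volume} bounds the total swap regret by
\[
6nB\,T^{1/(p+1)}\bigl(Cnd^2\log T+\log(1/\delta)\bigr)+nB.
\]
The claim follows from $B\le(np)^{22p^3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:public}]
Let $t_j=1+\tau_1+\dots+\tau_j$, and let $\omega_j$ be the state after $j$ steps. Since $2^{-p}\le1/T$, Lemmas~\ref{lem:public} and~\ref{lem:volume} apply with $G=H$. Part (a) follows from $1/\eta=O((n+\log T)\log^2T)$ and $H=O(\log^3T)$.

For (b), apply (a) with failure probability $\delta/|\mathcal G|$. Conditional on the schedule, add up the failure probabilities of all games in $\mathcal G$. This sum has expectation at most $\delta$, so it is at most $\delta$ for some schedule.
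\end{proof}

The proofs of Lemmas~\ref{lem:private} and~\ref{lem:public} both cancel the first $p$ terms of a Taylor series. The following estimate, proved in Appendix~\ref{app:basic}, controls the remainder.

\begin{lemma}[Complex shifts]\label{lem:shift}
Let $z$ be real, and let $w=\sum_j\zeta_jv(a^j)$ for arbitrary profiles $a^j$ and complex numbers with $\sum_j|\zeta_j|\le r\le1/4$. As functions of $z$, the density $\pi$ and all entries of the $K_i$ are holomorphic near $z+w$. Moreover,
\[
|\pi(z+w,a)|\le e^{6nr}\pi(z,a),\qquad |K_i(b,c)(z+w)|\le e^{3r}K_i(b,c)(z).
\]
\end{lemma}

\subsection{Near-invariance with private coins}\label{sec:private}
Given their number, the points of a Poisson process in a block are independent and uniform. Uniform \emph{integer} times imitate them poorly, because they can coincide and their gaps have the wrong moments. We need dice that never tie and that reproduce both the order and the low moments of uniform real times. Noncommutative polynomials express this requirement compactly.

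Let $\mathfrak A_k$ be the algebra of real polynomials in noncommuting letters $D,A_1,\dots,A_m$, in which we set to zero every word of length greater than $k$ and every word that contains some $A_c$ twice. Put $L=D+\sum_cA_c$.

\begin{definition}[Dice of order $k$]\label{def:dice}
A \emph{design} of length $B$ is a sequence $(c_t,\theta_t)_{t=1}^B$ with $c_t\in[m]$ and $\theta_t\ge0$. Its \emph{signature} is the left-to-right product
\[
S=\prod_{t=1}^Be^{D}\,(1+\theta_tA_{c_t}).
\]
The design has \emph{order $k\ge1$} if $S=e^{BL}$ in $\mathfrak A_k$. In that case, comparing the coefficients of $A_c$ gives $\sum_{t:c_t=c}\theta_t=B$. \emph{Die $c$} shows each $t$ with $c_t=c$ with probability $\theta_t/B$.
\end{definition}

\begin{lemma}[Polynomial-size dice]\label{lem:dice}
For all $m\ge2$ and $p\ge1$, there is a design of order $p$ and length $B\le m^{22p^3}$.
\end{lemma}

The construction is in Appendix~\ref{app:dice}. The private rule uses it with $m=np$.

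\begin{proof}[Proof of Lemma~\ref{lem:private}]
Fix the counts $\mathbf k=(k_1,\dots,k_n)$ and write $|\mathbf k|=\sum_ik_i$. Given the outcomes of the dice, the block acts by
\[
\oP_{\mathbf k}(\eta)=\prod_{t=1}^B\oT_\eta\,\oK_{(t)},
\]
where $\oK_{(t)}=\oK_i$ if player $i$ revises after round $t$, and $\oK_{(t)}=I$ if nobody does. Averaging over the counts and the dice gives
\begin{equation}\label{eq:block}
\oP(\eta)=e^{-n\eta B}\sum_{\mathbf k}\frac{(\eta B)^{|\mathbf k|}}{\prod_ik_i!}\,\E\,\oP_{\mathbf k}(\eta).
\end{equation}
Fix $(z,a)$ and set $F(\eta)=(\pi\oP(\eta))(z,a)/\pi(z,a)$.

\emph{Step 1: $F$ is bounded on a complex disc.} Let $\eta$ be complex with $|\eta|\le\eta_0=1/(6nB)$. The value $(\pi\oP_{\mathbf k}(\eta))(z,a)$ is a finite sum over sequences of profiles ending in $a$. Each summand is a product of one value of $\pi$ and at most $|\mathbf k|$ entries of the kernels $K_i$. Each factor is evaluated at $z$ minus a sum of at most $B$ vectors $\eta v(a')$, so Lemma~\ref{lem:shift} applies with $r=1/(6n)$. With all shifts removed, the sum equals $(\pi\prod_t\oK_{(t)})(z,a)$, which is at most $2^{|\mathbf k|}\pi(z,a)$ by Lemma~\ref{lem:balance}. Hence
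\[
\bigl|(\pi\oP_{\mathbf k}(\eta))(z,a)\bigr|\le e\,(2\sqrt e)^{|\mathbf k|}\pi(z,a)\le e\,4^{|\mathbf k|}\pi(z,a).
\]
The series for $F$ therefore converges uniformly. It is holomorphic inside the disc and satisfies $|F(\eta)|\le e\cdot e^{5nB\eta_0}<7$.

\emph{Step 2: $F(\eta)=1+O(\eta^{p+1})$.} Terms of \eqref{eq:block} with $|\mathbf k|>p$ contribute $O(\eta^{p+1})$. Suppose that $|\mathbf k|\le p$, and let $J$ be the set of the $|\mathbf k|$ dice that are rolled. In the identity $S=e^{BL}$, keep the words whose letters other than $D$ are exactly the $A_c$ with $c\in J$. On the left we obtain
\[
B^{|\mathbf k|}\,\E\prod_{t=1}^Be^DA_{(t)},
\]
where $A_{(t)}=A_c$ if die $c\in J$ shows $t$, and $A_{(t)}=1$ if none does. On the right, each retained word $w$ has coefficient $B^{|w|}/|w|!$.

In each word of length at most $p$, replace $D$ by $\eta\oD$ and every die of player $i$ by $\eta\oK_i$. The Taylor series of $\oT_\eta$ is $\exp(\eta\oD)$. Each resulting word arises from $\prod_ik_i!$ labelings of the dice. As an identity of Taylor series in $\eta$, we get
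\[
\frac{(\eta B)^{|\mathbf k|}}{\prod_ik_i!}\,\E\,\oP_{\mathbf k}(\eta)=\sum_w\frac{(\eta B)^{|w|}}{|w|!}\,w+O(\eta^{p+1}).
\]
Here $w$ ranges over words of length at most $p$ in $\oD,\oK_1,\dots,\oK_n$ with exactly $k_i$ copies of each $\oK_i$. Summing over $\mathbf k$ yields
\[
\oP(\eta)=e^{-n\eta B}\exp\Bigl(\eta B\Bigl(\oD+\sum_i\oK_i\Bigr)\Bigr)+O(\eta^{p+1})=\exp(\eta B\oL)+O(\eta^{p+1}).
\]
Since $\pi\oL=0$, the function $F-1$ has a zero of order at least $p+1$ at the origin.

By Step 1, $|F-1|\le8$ on the disc. The Schwarz lemma gives $|F(\eta)-1|\le8(|\eta|/\eta_0)^{p+1}$.
\end{proof}

\subsection{Near-invariance with a shared schedule}\label{sec:public}
With a shared schedule, we only need to imitate a single exponential waiting time. The next lemma is proved in Appendix~\ref{app:holding}.

\begin{lemma}[Integer holding times]\label{lem:holding}
Let $p\ge1$, $M=8p(p+1)$, and $H=8(p+1)M$. There is a random variable $\tau\in[H]$ with $\E\tau^k=k!\,M^k$ for $0\le k\le p$.
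\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:public}]
In one step, each player revises with probability $M\eta$, and these events are disjoint. By Lemma~\ref{lem:balance}, the revision stage maps $\pi$ to
\[
\pi+M\eta\sum_i\pi(\oK_i-I)=\pi-M\eta\,\pi\oD.
\]
Fix $(z,a)$ and let $g(s)=\pi(z-s\eta v(a),a)/\pi(z,a)$. Applying $\E\,\oT_{\eta\tau}$ gives
\[
\frac{(\pi\oP)(z,a)}{\pi(z,a)}=\E\bigl[g(\tau)-Mg'(\tau)\bigr].
\]
By \eqref{eq:eta-public}, we have $8H\eta\le1/4$ and $48nH\eta\le p\log2$. Lemma~\ref{lem:shift} shows that $g$ is holomorphic with $|g|\le2^p$ on $|s|\le8H$. Its Taylor coefficients therefore satisfy $g_0=1$ and $|g_k|\le2^p(8H)^{-k}$.

For $1\le k\le p$, Lemma~\ref{lem:holding} gives $\E[\tau^k-Mk\tau^{k-1}]=0$. For $k>p$, we use $|\tau^k-Mk\tau^{k-1}|\le(k+1)H^k\le(2H)^k$. It follows that
\[
\bigl|\E[g(\tau)-Mg'(\tau)]-1\bigr|\le2^p\sum_{k>p}4^{-k}\le2^{-p}.\qedhere
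\]
\end{proof}

\section{Conclusion}
Empirical play can approach correlated equilibrium at a rate arbitrarily close to $1/T$ under realized feedback, with polynomial dependence on the number of players. We obtain polylogarithmic regret with a shared schedule or in succinct games. We do not know whether private coins alone give $\mathrm{poly}(n,d,\log T)$ regret in all games. By Lemmas~\ref{lem:volume} and~\ref{lem:private}, designs of order $p$ and length $\mathrm{poly}(m,p)$ would suffice. Horizon-independent $\mathrm{poly}(n,d)$ regret under realized feedback also remains open.

\section*{AI use statement}
The results and text of this paper were produced by an AI model. The proofs have not been machine-checked.

\begin{thebibliography}{99}\small
\bibitem[Abbadi et~al.(2026)]{abbadi} O.~Abbadi, R.~Laraki, and P.~Mertikopoulos. Constant regret in general games via higher-order optimism. arXiv:2609.04113, 2026.
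\bibitem[Anagnostides et~al.(2022a)]{ana1} I.~Anagnostides, C.~Daskalakis, G.~Farina, M.~Fishelson, N.~Golowich, and T.~Sandholm. Near-optimal no-regret learning for correlated equilibria in multi-player general-sum games. \emph{STOC}, 2022.
\bibitem[Anagnostides et~al.(2022b)]{ana2} I.~Anagnostides, G.~Farina, C.~Kroer, C.-W.~Lee, H.~Luo, and T.~Sandholm. Uncoupled learning dynamics with $O(\log T)$ swap regret in multiplayer games. \emph{NeurIPS}, 2022.
\bibitem[Anantharam and Tsoucas(1989)]{tree} V.~Anantharam and P.~Tsoucas. A proof of the Markov chain tree theorem. \emph{Statistics \& Probability Letters}, 1989.
\bibitem[Bena\"im and Gauthier(2017)]{benaim} M.~Bena\"im and C.-E.~Gauthier. Self-repelling diffusions on a Riemannian manifold. \emph{Probability Theory and Related Fields}, 2017.
\bibitem[Bierkens et~al.(2019)]{zigzag} J.~Bierkens, P.~Fearnhead, and G.~Roberts. The zig-zag process and super-efficient sampling for Bayesian analysis of big data. \emph{Annals of Statistics}, 2019.
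\bibitem[Blum and Mansour(2007)]{bm} A.~Blum and Y.~Mansour. From external to internal regret. \emph{JMLR}, 2007.
\bibitem[Chen and Peng(2020)]{chenpeng} X.~Chen and B.~Peng. Hedging in games: Faster convergence of external and swap regrets. \emph{NeurIPS}, 2020.
\bibitem[Daskalakis et~al.(2021)]{dfg} C.~Daskalakis, M.~Fishelson, and N.~Golowich. Near-optimal no-regret learning in general games. \emph{NeurIPS}, 2021.
\bibitem[Ding and Anantharam(2026)]{ding} Q.~Ding and V.~Anantharam. True self-avoiding walk for accelerating Markov-chain Monte Carlo integration. arXiv:2605.30532, 2026.
\bibitem[Farina et~al.(2022)]{kernel} G.~Farina, C.-W.~Lee, H.~Luo, and C.~Kroer. Kernelized multiplicative weights for 0/1-polyhedral games. \emph{ICML}, 2022.
\bibitem[Ford et~al.(2023)]{ford} R.~Ford, J.~Grime, E.~Harshbarger, and B.~Pollock. Go first dice for five players and beyond. \emph{Recreational Mathematics Magazine}, 2023.
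\bibitem[Foster et~al.(2016)]{foster} D.~Foster, Z.~Li, T.~Lykouris, K.~Sridharan, and \'E.~Tardos. Learning in games: Robustness of fast convergence. \emph{NeurIPS}, 2016.
\bibitem[Gaven\v{c}iak et~al.(2026)]{ghr} T.~Gaven\v{c}iak, B.~Haeupler, and V.~Rozho\v{n}. General constructions of permutation-fair dice. arXiv:2610.15421, 2026.
\bibitem[Ha and Luo(2026)]{haluo} J.~Ha and H.~Luo. Cautiously adaptive optimistic Hedge in general-sum games: Constant regret and (doubly) exponential improvement. arXiv:2611.41020, 2026.
\bibitem[Hart and Mas-Colell(2000)]{hmc} S.~Hart and A.~Mas-Colell. A simple adaptive procedure leading to correlated equilibrium. \emph{Econometrica}, 2000.
\bibitem[Hart and Nisan(2018)]{hn} S.~Hart and N.~Nisan. The query complexity of correlated equilibria. \emph{Games and Economic Behavior}, 2018.
\bibitem[Liu et~al.(2026)]{liu} M.~Liu, G.~Farina, and A.~Ozdaglar. Constant individual regret in general games. arXiv:2608.31166, 2026.
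\bibitem[Liu et~al.(2022)]{lss} Y.~P.~Liu, A.~Sah, and M.~Sawhney. A Gaussian fixed point random walk. \emph{ITCS}, 2022.
\bibitem[Mai(2026)]{mai} Mai. Preprint on horizon-independent swap regret, 2026. Cited as described by V.~Pollatos and A.~Marchesi, arXiv:2611.33081.
\bibitem[Mertikopoulos et~al.(2018)]{mpp} P.~Mertikopoulos, C.~Papadimitriou, and G.~Piliouras. Cycles in adversarial regularized learning. \emph{SODA}, 2018.
\bibitem[Reutenauer(1993)]{lie} C.~Reutenauer. \emph{Free Lie Algebras}. Oxford University Press, 1993.
\bibitem[Soleymani and Piliouras(2026)]{morm} A.~Soleymani and G.~Piliouras. Multiplicative optimism for constant regret in games. arXiv:2609.21976, 2026.
\bibitem[Syrgkanis et~al.(2015)]{syrgkanis} V.~Syrgkanis, A.~Agarwal, H.~Luo, and R.~Schapire. Fast convergence of regularized learning in games. \emph{NeurIPS}, 2015.
\bibitem[Szeg\H{o}(1975)]{szego} G.~Szeg\H{o}. \emph{Orthogonal Polynomials}. AMS, fourth edition, 1975.
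\bibitem[Tsuchiya(2026)]{tsuchiya} T.~Tsuchiya. Sublogarithmic swap regret in multiplayer general-sum games via hybrid regularization. arXiv:2608.04149, 2026.
\end{thebibliography}

\appendix

\section{Complex Shifts}\label{app:basic}
\begin{proof}[Proof of Lemma~\ref{lem:shift}]
Fix $i$ and put $r_b=\sum_{j:a_i^j=b}|\zeta_j|$. Every entry in row $b$ of $w_i$ has modulus at most $r_b$, and $\sum_br_b\le r$. Writing $Q$ for the value of $Q_i$ at $z$, we have
\[
Q_i(b,c)(z+w)=\frac{Q(b,c)\,e^{w_i(b,c)}}{\sum_{c'}Q(b,c')\,e^{w_i(b,c')}}.
\]
The denominator is within $e^{r_b}-1$ of $1$. Since $r_b\le1/4$, its modulus is at least $2-e^{r_b}\ge e^{-2r_b}$. Thus the entry is holomorphic near $z+w$ and has modulus at most $e^{3r_b}Q(b,c)$.

Each entry of $K_i$ is a nonnegative combination of entries of $Q_i$, which gives the second bound. The function $\pi_i$ is a sum of products that use each row of $Q_i$ at most twice. Its modulus therefore grows by a factor of at most $e^{6r}$. Multiplying over players gives the first bound.
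\end{proof}

\section{Construction of the Dice}\label{app:dice}
For a word $w=x_1\cdots x_j$, write $[w]=[x_1,[x_2,\dots,[x_{j-1},x_j]\cdots]]$, where $[x,y]=xy-yx$. We use two classical facts \citep{lie}.
\begin{itemize}
\item (Baker--Campbell--Hausdorff) In the free algebra truncated at any degree, the logarithm of a product of exponentials of linear elements is a Lie polynomial.
\item (Dynkin--Specht--Wever) A homogeneous Lie polynomial $\sum_wE_w\,w$ of degree $j$ equals $\frac1j\sum_wE_w[w]$.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:dice}]
The design with $B=m$, $c_t=t$, and $\theta_t=m$ has order $1$. Given a design of order $k\ge1$ and length $B$, we build one of order $k+1$ by concatenating $R$ reweighted copies of it. The parameters are
\[
W=3\cdot2^k(m+1)^{k+1},\qquad V=2(k+1)W,\qquad N=V^{2k+4},\qquad R=(k+1)WN=VN/2.
\]
We work in $\mathfrak A_{k+1}$ and write $X=BL$ and $Y_c=BA_c$. In this algebra, an element of degree $k+1$ times any element without constant term is zero.

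\paragraph{Step 1. The error is a combination of brackets.}
The given signature is $S=e^X+E=\exp(X+E)$, where $E=\sum_wE_w\,w$ is homogeneous of degree $k+1$. Since $1+\theta A_c=e^{\theta A_c}$, the element $X+E$ is the image of a Lie polynomial. The free Lie algebra is graded by the number of occurrences of each letter, so deleting the words with a repeated $A_c$ leaves a Lie polynomial. Hence $E=\frac1{k+1}\sum_wE_w[w]$.

Every letter has total weight $B$ in the product defining $S$. So the coefficient of a word of length $k+1$ lies in $[0,B^{k+1}]$, both in $S$ and in $e^X$. This gives $|E_w|\le B^{k+1}$. Substitute $BD=X-\sum_cY_c$ and $BA_c=Y_c$, and expand the brackets. Each new word arises from at most $2^{k+1}$ old words. Therefore
\begin{equation}\label{eq:E}
E=\sum_{w\in\{X,Y_1,\dots,Y_m\}^{k+1}}\varepsilon_w[w],\qquad|\varepsilon_w|\le2^{k+1}.
\end{equation}

\paragraph{Step 2. The signature of reweighted copies.}
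Put $Y_c(s)=e^{sX}Y_ce^{-sX}$. This is a polynomial of degree at most $k$ in $s$. Let $E_c$ be the part of $E$ formed by the words that contain $A_c$.

For $\gamma\in[-1,1]$, multiplying all weights of die $c$ by $1+\gamma$ gives another design. Its signature is obtained from $S$ by the substitution $A_c\mapsto(1+\gamma)A_c$, and so equals
\[
e^{X+\gamma Y_c}+E+\gamma E_c=\Bigl(1+\gamma\int_0^1Y_c(s)\,ds\Bigr)e^X+E+\gamma E_c.
\]
The first-order expansion of the exponential is exact here, because higher powers of $\gamma$ multiply words with a repeated $A_c$.

Concatenate $R$ such copies, with parameters $(b_t,\gamma_t)$ in place of $(c,\gamma)$ for $t=0,\dots,R-1$. Moving the factors $e^X$ to the right shows that the signature is
\begin{equation}\label{eq:concat}
\Psi\,e^{RX}+RE+\sum_t\gamma_tE_{b_t},\qquad\text{where }\ \Psi=\prod_{t=0}^{R-1}\Bigl(1+\gamma_t\int_t^{t+1}Y_{b_t}(s)\,ds\Bigr).
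\end{equation}
It suffices to arrange that
\begin{equation}\label{eq:goal}
\Psi=1-RE.
\end{equation}
Indeed, the degree-one part of \eqref{eq:goal} says that $\sum_{t:b_t=c}\gamma_t=0$ for every $c$. The last sum in \eqref{eq:concat} then vanishes, and the signature is $(1-RE)e^{RX}+RE=e^{RBL}$.

\paragraph{Step 3. Factoring $1-RE$.}
Suppose that $g=1+x+\cdots$ and $h=1+y+\cdots$, where $x$ and $y$ are homogeneous of degrees $1$ and $j$ and the omitted terms have higher degree. Then $ghg^{-1}h^{-1}=1+[x,y]$ up to terms of degree greater than $j+1$. By induction, for $w=x_1\cdots x_{k+1}$, the nested group commutator of $e^{\lambda_1x_1},\dots,e^{\lambda_{k+1}x_{k+1}}$ equals $1+\lambda_1\cdots\lambda_{k+1}[w]$. It is a product of $3\cdot2^k-2$ exponentials, in which the exponents of each letter sum to zero.

For each $w$ in \eqref{eq:E}, choose real $\lambda$'s of equal modulus with product $-R\varepsilon_w$. Their modulus is at most $2R^{1/(k+1)}\le2\sqrt R$. Multiplying the commutators over all $w$ writes $1-RE$ as a product of at most $W$ factors of the form $e^{\lambda X}$ or $e^{\lambda Y_c}=1+\lambda Y_c$. Move the factors $e^{\lambda X}$ to the right, where they cancel. After padding with trivial factors, we obtain
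\begin{equation}\label{eq:factors}
1-RE=\prod_{j=1}^W\bigl(1+\alpha_jY_{e_j}(s_j)\bigr),\qquad|\alpha_j|\le2\sqrt R,\quad|s_j|\le2W\sqrt R\le R,
\end{equation}
for some indices $e_j\in[m]$.

\paragraph{Step 4. Realizing the factors with nonnegative weights.}
Split the $R$ copies into $W$ consecutive windows, and split each window into $k+1$ cells of $N$ copies. Window $j$ will produce factor $j$ of \eqref{eq:factors}. Let $\xi_0<\dots<\xi_{k+1}$ be the endpoints of its cells, and let $\Lambda_0,\dots,\Lambda_{k+1}$ be the Lagrange basis polynomials for these points. For a polynomial $P$ of degree at most $k$, interpolating its antiderivative and differentiating gives
\begin{equation}\label{eq:lagrange}
P(s)=\sum_{l=1}^{k+1}\Lambda_l'(s)\int_{\xi_0}^{\xi_l}P=\sum_{q=1}^{k+1}\Bigl(\sum_{l=q}^{k+1}\Lambda_l'(s)\Bigr)\int_{\xi_{q-1}}^{\xi_q}P.
\end{equation}
For every copy $t$ in cell $q$ of window $j$, choose
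\[
b_t=e_j,\qquad\gamma_t=\alpha_j\sum_{l=q}^{k+1}\Lambda_l'(s_j).
\]
Since $Y_c(s)Y_c(s')=0$, the factors of $\Psi$ in this window multiply to $1+\sum_t\gamma_t\int_t^{t+1}Y_{e_j}$. By \eqref{eq:lagrange}, applied to each coefficient of $Y_{e_j}$, this equals $1+\alpha_jY_{e_j}(s_j)$. So \eqref{eq:goal} holds.

It remains to check that $|\gamma_t|\le1$. The nodes are at least $N$ apart, and $|s_j-\xi_l|\le2R=VN$. Hence $|\Lambda_l'(s_j)|\le(k+1)V^k/N$. Using $|\alpha_j|\le\sqrt{2VN}$, $\sqrt{2V}\le V$, and $(k+1)^2\le V$, we get
\[
|\gamma_t|\le\frac{\sqrt{2VN}\,(k+1)^2V^k}{N}\le\frac{V^{k+2}}{\sqrt N}=1.
\]

\paragraph{Step 5. The length.}
For $m\ge2$ we have $V\le m^{4k+5}$, so $R\le V^{2k+5}\le m^{63k^2}$. Applying the construction for $k=1,\dots,p-1$ gives a design of order $p$ and length at most $m^{1+21p^3}\le m^{22p^3}$.
\end{proof}

\section{Construction of the Holding Times}\label{app:holding}
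We use the Laguerre polynomials $\mathcal L_k(y)=\sum_{j=0}^k\binom kj(-y)^j/j!$. They are orthonormal for the weight $e^{-y}$ on $[0,\infty)$ and satisfy $|\mathcal L_k(y)|\le e^{y/2}$ there \citep[Section~5.1 and (7.21.3)]{szego}. Since $y^j/j!\le4^je^{y/4}$, they also satisfy $|\mathcal L_k(y)|\le5^ke^{y/4}$.

\begin{proof}[Proof of Lemma~\ref{lem:holding}]
We seek $w_1,\dots,w_H\ge0$ with $\sum_tw_t(t/M)^k=k!$ for $0\le k\le p$. Suppose that there is no solution. By Farkas' lemma, some polynomial $P$ of degree at most $p$ satisfies
\[
P(t/M)\ge0\ \text{ for all }t\in[H],\qquad\int_0^\infty P(x)e^{-x}\,dx<0.
\]
Let $f(x)=P(x)e^{-x}$, scaled so that $\int_0^\infty|f|=1$. Its negative part $f^-$ then has integral greater than $1/2$.

The functions $\phi_k(x)=\sqrt2\,\mathcal L_k(2x)e^{-x}$ for $0\le k\le p$ are orthonormal on $[0,\infty)$ and bounded by $\sqrt2$. The function $f$ lies in their span, and its coefficients $\int f\phi_k$ have modulus at most $\sqrt2$. The two bounds on $\mathcal L_k$ give
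\[
|f(x)|\le2(p+1)\min\{1,\ 5^pe^{-x/2}\}.
\]
If $P$ is negative somewhere in $((t-1)/M,t/M]$ with $t\in[H]$, then it has a root in that interval. This can happen for at most $p$ values of $t$. Since $H/M=8(p+1)$,
\[
\int_0^\infty f^-\le\frac{2p(p+1)}M+4(p+1)5^pe^{-4(p+1)}<\frac14+\frac14,
\]
a contradiction. So the weights exist, and the equation for $k=0$ makes them a probability distribution. They can be found by solving a linear program with $O(p^3)$ variables.
\end{proof}

\section{Polyhedral games}\label{app:poly}
Player $i$ stores $z_i=(s,y)\in\R\times\R^\kappa$, initially uniform on $[0,1]^{\kappa+1}$, and starts from a fixed strategy. After playing $x$ and observing $g$, it adds $\eta v_i$ to $z_i$, where $v_i=\frac12(\ip xg,g)$. For $x'\in\mathcal X_i$, put $\ell(x')=\ip{x'}g$ and $z_i[x']=s-\ip y{x'}$. Define a distribution on $\mathcal X_i\cup\{\bot\}$ by
\[
q(x')=\frac{e^{z_i[x']}}{Z},\qquad q(\bot)=\frac1Z,\qquad Z=1+\sum_{x'\in\mathcal X_i}e^{z_i[x']}.
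\]
To revise, the player draws $x'\sim q$. If $x'\ne\bot$, it switches to $x'$ with probability $1-\ell(x')$. The timing rules are unchanged. Computing $Z$ takes one evaluation of the kernel of \citet{kernel}. In an extensive-form game, one upward and one downward pass through the player's tree compute $Z$ and sample from $q$.

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Set $\pi_i(z_i,x)=q(\bot)q(x)=e^{z_i[x]}/Z^2$ and $\pi=\prod_i\pi_i$. The proofs of Lemmas~\ref{lem:private} and~\ref{lem:public} use the specific form of $\pi$ and $K_i$ only through Lemmas~\ref{lem:balance} and~\ref{lem:shift}. It therefore suffices to verify these two lemmas and the analogue of Lemma~\ref{lem:volume}.

\emph{Balance.} Let $\bar\ell=\sum_{x'\in\mathcal X_i}q(x')\ell(x')$. The revision kernel is
\[
K_i(x',x)=q(x)\bigl(1-\ell(x)\bigr)+\one\{x'=x\}\bigl(q(\bot)+\bar\ell\bigr).
\]
Since $\sum_{x'\in\mathcal X_i}q(x')=1-q(\bot)$, we get
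\[
\sum_{x'\in\mathcal X_i}\pi_i(z_i,x')K_i(x',x)=(1+u_i)\,\pi_i(z_i,x),\qquad u_i=\sum_{x'\in\mathcal X_i}q(x')\bigl(\ell(x')-\ell(x)\bigr)\in[-1,1].
\]
When $x$ is played, the derivative of $z_i[x']$ along $v_i$ is $\frac12(\ell(x)-\ell(x'))$. The logarithmic derivative of $e^{z_i[x]}/Z^2$ is therefore $u_i$. This proves Lemma~\ref{lem:balance}.

\emph{Complex shifts.} The shift $w$ changes each $z_i[x']$ by at most $r$ in modulus. As in Appendix~\ref{app:basic}, each value of $q$ grows in modulus by a factor of at most $e^{3r}$. The kernel is a nonnegative combination of these values, and $\pi_i$ is a product of two of them. This proves Lemma~\ref{lem:shift}.

\emph{Volume.} Let $\Phi(z)=\sum_i\max\{0,\max_xz_i[x]\}$. Then $\pi\le e^{-\Phi}$, because $\pi_i\le1/Z$. Since $z_i^0[x]\ge-\kappa$,
\[
\Phi(z^t)\ge\frac\eta2\sum_i\max\{\Reg_i^t,0\}-n\kappa.
\]
On $\|z\|_\infty\le2$, we have $|z_i[x]|\le2(\kappa+1)$ and $Z\le(2e^2)^{\kappa+1}$, so $\pi\ge e^{-8n(\kappa+1)}$. There are at most $2^{n\kappa}$ profiles, and $z$ has dimension $n(\kappa+1)$. External regret also changes by at most $1$ per round. The proof of Lemma~\ref{lem:volume} now gives, with probability at least $1-\delta$,
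\[
\max_{t\le T}\sum_i\max\{\Reg_i^t,0\}\le\frac{Cn\kappa\log T+2\log(1/\delta)}\eta+nG.\qedhere
\]
\end{proof}

\section{Pure actions force polynomial dependence on $d$}\label{app:lower}
A standard small-support argument shows that the $\log d$ dependence of \citet{haluo} cannot carry over to dynamics that play pure actions. Let $h=4^j$ with $j\ge1$, and let $G=(\one\one^\top-2I_4)^{\otimes j}$. This is a symmetric $h\times h$ sign matrix with $G^2=hI$ and all row sums equal to $\sqrt h$.

Player 1 chooses a row $b$. Player 2 chooses a column $c$ and a sign $\sigma$, so $d=2h$. Their losses are $(1+\sigma G_{bc})/2$ and $(1-\sigma G_{bc})/2$.

After $T=h/4$ rounds, the empirical distribution $\bar x$ of player 1 has support of size at most $T$. Hence $\|G\bar x\|_\infty\ge\|\bar x\|_2\ge2/\sqrt h$. On the other hand, a uniformly random row gives $\E\,\sigma G_{bc}\le1/\sqrt h$ against every action of player 2. The two realized losses sum to $1$ in each round, so every sequence of play satisfies
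\[
\Reg_1^T+\Reg_2^T\ge\frac T2\Bigl(\frac2{\sqrt h}-\frac1{\sqrt h}\Bigr)=\frac{\sqrt h}8=\Omega(\sqrt d).
\]

\end{document}
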